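\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\asdim}{\operatorname{asdim}}

\begin{document}

\title{Hilbert's Fifth Problem for Coarse Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
	We prove that a large-scale geodesic coarse group of finite asymptotic dimension, or of subexponential growth, is coarsely isomorphic to $\R^n$.
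	Consequently, a group with a conjugation-invariant word norm has infinite asymptotic dimension unless finitely many quasimorphisms map it quasi-isometrically onto a Euclidean space.
\end{abstract}

\section{Introduction}

The solution of Hilbert's fifth problem by Gleason, Montgomery and Zippin \cite{g52,mz55} says that a locally compact, locally connected group of finite dimension is a Lie group. Gleason and Palais \cite{gp57} later removed local compactness, provided the group is locally arcwise connected. So a continuous group law, enough paths and a bound on the dimension force a space to be Euclidean at small scales. This paper is about the same problem at large scales.

The large-scale counterparts of topological groups are the \emph{coarse groups} of Leitner and Vigolo \cite{lv}. These are spaces with a multiplication that respects the coarse geometry and satisfies the group axioms up to bounded error. The main examples are groups with a bi-invariant metric. Among them are commutator length, fragmentation norms on diffeomorphism groups and Hofer's metric; see Burago, Ivanov and Polterovich \cite{bip08}. Such spaces are usually far from proper, and the natural measure of their size is Gromov's asymptotic dimension.

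This dimension is known in cases where one has enough explicit invariants. Calegari and Zhuang \cite{cz08} used quasimorphisms to show that it is infinite for commutator length in non-elementary hyperbolic groups. Kapovich and Polterovich asked whether Hofer's metric for the two-sphere is quasi-isometric to a line. The negative answer came from spectral invariants, which produce flats of every dimension \cite{chs24,ps23}. Kawasaki, Kimura, Maruyama, Matsushita and Mimura \cite{kkmmm} expressed the asymptotic dimension of certain coarse groups built from stable commutator length in terms of quasimorphisms. However, an unbounded bi-invariant metric need not come with any unbounded quasimorphism, as the simple groups of Muranov \cite{m10} show.

The closest general results that we know of assume either local finiteness or homogeneity. Trofimov \cite{t84} proved that a connected, locally finite graph with a transitive group of automorphisms of bounded displacement is quasi-isometric to some $\Z^n$. By a theorem of Polymath \cite{p18}, a length function on a group which is homogeneous up to an additive constant is close to the pullback of a Banach norm. We assume neither, and we do not need an exact group law.

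\begin{definition} \label{defcoarsegroup}
	A \emph{coarse group} is a metric space $X$ with a point $e$ and maps $(x,y) \mapsto xy$ and $x \mapsto x^{-1}$ satisfying the following.
	\begin{itemize}
		\item There is a non-decreasing function $\rho \colon [0,\infty) \to [0,\infty)$ such that always $d(xy,x'y') \leq \rho(d(x,x')+d(y,y'))$.
		\item The distances $d((xy)z,x(yz))$, $d(ex,x)$, $d(xe,x)$, $d(xx^{-1},e)$ and $d(x^{-1}x,e)$ are bounded independently of $x,y,z$.
	\end{itemize}
	A \emph{coarse isomorphism} between coarse groups is a coarse equivalence $q$ for which $d(q(xy),q(x)q(y))$ is bounded.
\end{definition}

A metric space is \emph{large-scale geodesic} if it is quasi-isometric to a connected graph, of arbitrary degrees. Word metrics and length metrics have this property. It replaces local arcwise connectedness in our main result.

\begin{theorem} \label{thmmain}
	For a large-scale geodesic coarse group $X$ the following are equivalent.
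	\begin{itemize}
		\item[a)] The asymptotic dimension of $X$ is finite.
		\item[b)] The growth of $X$ is subexponential.
		\item[c)] For some $n \geq 0$ the coarse group $X$ is coarsely isomorphic to $(\R^n,+)$.
	\end{itemize}
\end{theorem}

Some connectedness is necessary. The direct sum of countably many copies of a non-abelian finite group, normed by the index of the last non-trivial coordinate, has asymptotic dimension $0$ and unbounded commutators.

Leitner and Vigolo \cite{lv} ask whether every coarse group is coarsely isomorphic to one with an exact group law. Oh and Pengitore \cite{op} ask whether every coarsely transitive graph is quasi-isometric to a transitive one. By Theorem~\ref{thmmain}, both answers are positive within the class of finite-dimensional, large-scale geodesic coarse groups. For exact groups the theorem takes the following form.

\begin{theorem} \label{thmnorms}
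	Let $G$ be a group with a bi-invariant, large-scale geodesic metric. Let $Q$ be the space of homogeneous quasimorphisms $G \to \R$ that are bounded on bounded sets. If $\asdim G=n<\infty$, then $\dim Q=n$, and every basis of $Q$ defines a quasi-isometry $G \to \R^n$.
	
	In particular, if $Q=\{0\}$, then $G$ is bounded or has infinite asymptotic dimension.
\end{theorem}

Our proof uses several classical ideas. Sweeping a cell of maximal dimension along a path goes back to Gleason and Palais \cite{gp57}. Applying the solution of Hilbert's fifth problem to a rescaled limit is Gromov's method \cite{g81}. Linear growth of powers is the property that drives Gleason's argument \cite{g52}, and the final map to $\R^n$ is a homogenization in the manner of Hyers \cite{h41}. The additional difficulty here is that every use of a group axiom creates an error. A rescaled limit only shows that errors are sublinear, whereas the theorem asserts that they are bounded.

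Our methods leave two questions open.

\begin{question}
	Can subexponential growth in Theorem \ref{thmmain} be weakened to bounded geometry? This is possible if the group law is exact; see Remark \ref{remexact}.
\end{question}

\begin{question}
	A large-scale geodesic coarse group of infinite asymptotic dimension contains large, almost flat cubes of every dimension; see Remark \ref{remdichotomy}. Does it contain a coarsely embedded $\Z^k$ for every $k$?
\end{question}

\subsection{Organization of the paper}

In Section 2 we normalize the metric, estimate powers and recall asymptotic cones.

In Section 3 we show that a finite-dimensional coarse group has a Euclidean asymptotic cone.

In Section 4 we pass from one good scale to all scales. We prove that commutators are sublinear and that approximate roots exist.

In Section 5 we show that powers grow linearly and finish the proof of Theorem \ref{thmmain}.

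In Section 6 we deduce Theorem \ref{thmnorms} and give examples.

\section{Preliminaries and basic results}

\subsection{Dimension and growth}

We allow distinct points of a metric space to have distance $0$. One has $\asdim X \leq n$ if for every $r>0$ there is a cover of $X$ by sets of uniformly bounded diameter such that each set of diameter at most $r$ meets at most $n+1$ of them. This is a coarse invariant, and $\asdim \R^n=n$; see \cite{bd08}.

We say that $X$ has \emph{subexponential growth} if for some $r>0$ the ball of radius $R$ around a base point can be covered by $2^{o(R)}$ balls of radius $r$. This is a quasi-isometry invariant. Coarse equivalences between large-scale geodesic spaces are quasi-isometries. Hence in Theorem \ref{thmmain} statement c) implies a) and b).

\subsection{Normalizing the metric}

\begin{lemma} \label{lemnormal}
	Every large-scale geodesic coarse group is coarsely isomorphic, by a quasi-isometry, to a coarse group $(X,d)$ satisfying the following for some $C \geq 1$.
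	\begin{itemize}
		\item[\textup{(N1)}] We have $d(xy,x'y') \leq d(x,x')+d(y,y')+C$.
		\item[\textup{(N2)}] The five distances in Definition \ref{defcoarsegroup} are at most $C$.
		\item[\textup{(N3)}] Any two points $x,y$ are joined by a sequence $x=x_0,\dots,x_l=y$ with $d(x_{j-1},x_j) \leq C$ and $l \leq d(x,y)+C$.
	\end{itemize}
\end{lemma}

\begin{proof}
	The structure of a coarse group can be transported along a quasi-isometry. So we may assume that $X$ is the vertex set of a connected graph with path metric $d_0$. Then multiplication is $L$-Lipschitz in each variable, where $L=\max\{1,\rho(1)\}$. Let $C_0$ bound the five distances and put
	\[
	d(x,y)=\sup_{a,b \in X} d_0\big((ax)b,(ay)b\big).
	\]
	Then $d_0-4C_0 \leq d \leq L^2d_0$, which gives (N2) and (N3). With respect to $d_0$, the point $(a(cx))b$ lies within $LC_0$ of $((ac)x)b$, and $(a(xc))b$ lies within $(L+1)C_0$ of $(ax)(cb)$. Therefore $d(cx,cy)$ and $d(xc,yc)$ are at most $d(x,y)+2(L+1)C_0$. This gives (N1).
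\end{proof}

Until the end of Section 5, $X$ is a coarse group satisfying (N1)--(N3).

\begin{notation}
	Constants implied by $O(\cdot)$ depend on $C$ only. We write $x \approx y$ if $d(x,y)=O(1)$. We put $|x|=d(e,x)$ and $B(R)=\{x \mid |x| \leq R\}$. Further, let
	\[
	\iota_g(x)=(g^{-1}x)g \quad \text{and} \quad \kappa(R)=\sup\{d(\iota_g(x),x) \mid x \in B(R),\, g \in X\}.
	\]
\end{notation}

By (N1) and (N2), a computation that uses the group axioms a fixed number of times is valid up to $\approx$. In particular, left translations, right translations and the maps $\iota_g$ change distances by $O(1)$. Hence $|x^{-1}y|=d(x,y)+O(1)$. We also have
\[
\iota_g(xy) \approx \iota_g(x)\iota_g(y), \qquad \iota_h(\iota_g(x)) \approx \iota_{gh}(x), \qquad xg \approx g\,\iota_g(x),
\]
and
\begin{equation} \label{eqconj}
d(xg,gx) \leq \kappa(|x|)+O(1), \qquad d(\iota_g(x),x) \leq 2\min\{|g|,|x|\}+O(1).
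\end{equation}

\paragraph{Chains.}
Let $R \geq C$ and $x \in X$. Keeping every $\lfloor R/C \rfloor$-th point in (N3), we get a sequence $e=x_0,\dots,x_l=x$ with $d(x_{j-1},x_j) \leq R$ and $l=O(|x|/R+1)$. We call it an \emph{$R$-chain} to $x$. Its \emph{increments} $u_j=x_{j-1}^{-1}x_j$ satisfy $|u_j| \leq R+O(1)$ and $x_j \approx x_{j-1}u_j$.

\paragraph{Powers.}
We define $x^0=e$ and $x^{m+1}=x^mx$.

\begin{lemma} \label{lempowers}
	For $x,y,g \in X$ and integers $m \geq 1$, $l \geq 0$ we have the following.
	\begin{enumerate}
		\item $d(x^m,y^m) \leq m(d(x,y)+C)$ and $|x^m| \leq m(|x|+2C)$.
		\item $d(x^kx^l,x^{k+l})=O(l+1)$ for all $k \geq 0$, and $d((x^l)^m,x^{lm})=O(m(l+1))$.
		\item $d((xy)^m,x^my^m) \leq m(\kappa(|x|)+O(1))$.
		\item $d(\iota_g(x)^m,\iota_g(x^m))=O(m)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	All statements are inductions based on (N1), and 1.\ and 4.\ need nothing more. The first half of 2.\ follows by induction on $l$ from $x^kx^{l+1} \approx (x^kx^l)x$. It implies the second half by induction on $m$. For 3.\ note that $(x^my^m)(xy) \approx (x^m(y^mx))y$. By \eqref{eqconj} this lies within $\kappa(|x|)+O(1)$ of $(x^m(xy^m))y \approx x^{m+1}y^{m+1}$. So each step adds at most $\kappa(|x|)+O(1)$ to the error.
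\end{proof}

\subsection{Asymptotic cones} \label{chcones}

Fix a non-principal ultrafilter $\omega$ on the positive integers. A \emph{scale} is a sequence $S=(S_i)$ of positive real numbers tending to infinity. The asymptotic cone $X_S$ consists of the classes $[x_i]$ of sequences in $X$ with $\lim_\omega |x_i|/S_i<\infty$. The distance is $\lim_\omega d(x_i,y_i)/S_i$, and sequences at distance $0$ are identified. This is a complete metric space; see \cite{dk18}.

By (N1) and (N2), the product $[x_i][y_i]=[x_iy_i]$ makes $X_S$ a group with a bi-invariant metric. We denote its identity by $1$ and again write $|g|=d(1,g)$.

\paragraph{Paths in the cone.}
Let $g=[g_i] \in X_S$. Choose sequences from $e$ to $g_i$ as in (N3). Running through them at unit speed gives maps $c_i \colon \R \to X$ with
\[
d(c_i(s),c_i(t)) \leq C|s-t|+C,
\]
such that $c_i(t)=e$ for $t \leq 0$ and $c_i(t)=g_i$ for $t \geq |g_i|+C$. Then $\gamma(t)=[c_i(S_it)]$ is a $C$-Lipschitz path with $\gamma(0)=1$ and $\gamma(|g|)=g$. It follows that $X_S$ is connected and locally connected.

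\section{From finite dimension to a Euclidean cone}

We will reduce both a) and b) of Theorem \ref{thmmain} to the following condition.

\begin{definition}
	We call $X$ \emph{thin} if for every $\eta>0$ there are arbitrarily large $R$ such that $B(R)$ is covered by at most $2^{\eta R}$ balls of radius $\eta R$.
\end{definition}

Subexponential growth clearly implies that $X$ is thin. In this section we show that finite asymptotic dimension does so too. We use the maximum norm on $\R^k$.

\subsection{Flats}

\begin{definition}
	We say that $X$ has \emph{flats of dimension $k$} if there is $A \geq 1$ with the following property. For every $\eps>0$ there are $R \geq 1/\eps$ and $f \colon \R^k \to X$ such that
	\begin{itemize}
		\item[(F1)] $d(f(u),f(v)) \leq A\|u-v\|+A$ for all $u,v$;
		\item[(F2)] $d(f(u),f(v)) \geq A^{-1}\|u-v\|-\eps R$ whenever $\|u\|,\|v\| \leq R$.
	\end{itemize}
\end{definition}

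There are always flats of dimension $0$. The next lemma depends on the additive constant in (F1) being independent of $R$.

\begin{lemma} \label{lemlebesgue}
	If $X$ has flats of dimension $k$, then $\asdim X \geq k$.
\end{lemma}

\begin{proof}
	Suppose not. Then $k \geq 1$, and $X$ has a cover by sets of diameter at most some $D$ such that each set of diameter at most $2A$ meets at most $k$ of them. Take $R$ and $f$ for a small $\eps$ and let $M=\lfloor R \rfloor$. Divide $[-M,M]^k$ into closed unit cubes. Label each of them with a member of the cover containing the image of its centre.
	
	By (F1), the unit cubes containing a given point carry at most $k$ labels. Lebesgue's covering theorem \cite{hw41} states that in a finite closed cover of a $k$-cube of multiplicity at most $k$, some member meets two opposite faces. So there are two unit cubes with the same label whose centres have distance $2M-1$. Now (F2) gives $A^{-1}(2M-1)-\eps R \leq D$, which is false for small $\eps$.
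\end{proof}

\begin{lemma} \label{lemblowup}
	Let $S$ be a scale. Let $h_i \colon \R^k \to X$ be maps satisfying \textup{(F1)} with a common constant, and assume $h_i(0) \approx e$. Define a Lipschitz map $H \colon \R^k \to X_S$ by $H(u)=[h_i(S_iu)]$. Suppose there is a Lipschitz map $\Phi \colon X_S \to \R^k$ such that $\Phi \circ H$ has an invertible derivative at some point $p$. Then $X$ has flats of dimension $k$.
\end{lemma}

\begin{proof}
	The assumptions on $\Phi$ yield $a>0$ such that for every $\eps>0$ there is $\delta>0$ with
	\[
	d(H(p+u),H(p+v)) \geq a\|u-v\|-\eps\delta/2 \quad \text{whenever } \|u\|,\|v\| \leq \delta.
	\]
	By (F1), the functions $d(h_i(S_iu),h_i(S_iv))/S_i$ converge along $\omega$ uniformly on compact sets. Thus for $\omega$-almost all $i$ the number $R=\delta S_i$ is at least $1/\eps$ and the map $f(u)=h_i(S_ip+u)$ satisfies (F2) with $A=1/a$. It also satisfies (F1), and neither constant depends on $\eps$.
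\end{proof}

\subsection{Maximal flats}

\begin{proposition} \label{propmaxflat}
	Assume that $X$ has flats of dimension $n$ but not of dimension $n+1$. Then some asymptotic cone of $X$ is bi-Lipschitz equivalent to $\R^n$.
\end{proposition}

\begin{proof}
	Take $R_i$ and $f_i \colon \R^n \to X$ for $\eps=1/i^2$. After a left translation, which changes distances by $O(1)$, we have $f_i(0) \approx e$. Let $S_i=R_i/i$. Then $F(u)=[f_i(S_iu)]$ defines a bi-Lipschitz embedding $F \colon \R^n \to X_S$ with $F(0)=1$. Its image $E$ is closed.
	
	Suppose there is a point $g \in X_S \setminus E$, and let $\delta=d(g,E)>0$. Take $c_i$ and $\gamma$ for $g$ as in Section \ref{chcones}. By (N1), the maps
	\[
	h_i \colon \R^n \times \R \to X, \quad (u,t) \mapsto f_i(u)c_i(t)
	\]
	satisfy (F1) with a common constant. Their rescaled limit is $H(u,t)=F(u)\gamma(t)$.
	
	Right translation by $g$ is an isometry, so $F(u)g \mapsto u$ is a Lipschitz map on $Eg$. Extend it coordinatewise to a Lipschitz map $\Psi \colon X_S \to \R^n$. Put
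	\[
	\psi(x)=\max\{0,\delta-d(x,g)\} \quad \text{and} \quad \Theta=(\Psi,\psi) \circ H \colon \R^{n+1} \to \R^{n+1}.
	\]
	Consider the box $W=[-M,M]^n \times [0,|g|]$. For large $M$ the function $\psi \circ H$ vanishes on the side faces of $W$. It vanishes on the bottom face by the choice of $\delta$. On the top face we have $\Theta(u,|g|)=(u,\psi(F(u)g))$.
	
	\emph{Claim:} The set $\Theta(W)$ contains every point $p=(v,s)$ with $\|v\|<M$ and $0<s<\psi(F(v)g)$.
	
	\emph{Proof:} For $n=0$ this is the intermediate value theorem, so let $n \geq 1$. The description of the faces shows that $p \notin \Theta(\partial W)$. Consider the map from $\partial W$ to the $n$-sphere sending $w$ to the direction of $\Theta(w)-p$. The upward direction has exactly one preimage, namely $(v,|g|)$. At nearby points $(u,|g|)$ the first $n$ coordinates of the map form a positive multiple of $u-v$. Hence the map has degree $\pm 1$ and does not extend over $W$. This proves the claim.
	
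	Since $\psi(F(0)g)=\delta$, the points in the claim form a non-empty open set. A Lipschitz map $\R^{n+1} \to \R^{n+1}$ is differentiable almost everywhere, and its image is a null set if the Jacobian vanishes almost everywhere; see \cite{eg92}. So $\Theta$ has an invertible derivative somewhere. Lemma \ref{lemblowup} now gives flats of dimension $n+1$, a contradiction. Therefore $E=X_S$.
\end{proof}

\begin{corollary} \label{corthin}
	If there is a $k$ such that $X$ has no flats of dimension $k$, then $X$ is thin. This holds in particular if $\asdim X<\infty$.
\end{corollary}

\begin{proof}
	By Proposition \ref{propmaxflat} some cone $X_S$ has a compact unit ball. Suppose that thinness fails for $\eta$. Then for all large $i$ the ball $B(S_i)$ contains more than $2^{\eta S_i}$ points at mutual distance at least $\eta S_i$. They give an infinite $\eta$-separated subset of the unit ball of $X_S$, which is impossible. The last statement follows from Lemma \ref{lemlebesgue}.
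\end{proof}

\section{Commutators and roots}

In this section $X$ is thin.

\subsection{Commutators are sublinear}

\begin{proposition} \label{propsublinear}
	We have $\kappa(r)/r \to 0$ as $r \to \infty$.
\end{proposition}

\begin{proof}
	Let $\eta>0$. Choose a large $R \geq 1/\eta$ and a finite cover of $B(R)$ by balls of radius $\eta R$. There is a finite set $\Sigma \subset B(R/2)$ such that every point of $B(R/2)$ lies within $2\eta R$ of $\Sigma$. As $R$ is large, $\iota_g(\Sigma) \subset B(R)$ for all $g \in X$. Define the \emph{type} of $g$ by recording, for each $u \in \Sigma$, a ball of the cover that contains $\iota_g(u)$. There are finitely many types, so for some $D$ every type that occurs is represented in $B(D)$.
	
	Let $g \in X$ and choose $h \in B(D)$ of the same type. Then
	\[
	d(\iota_g(u),\iota_h(u))=O(\eta R) \quad \text{for all } u \in B(R/2).
	\]
	Let $x \in X$ and take an $R/4$-chain $x_0,\dots,x_l$ to $x$. Its increments lie in $B(R/2)$. Since $\iota_g(x_j) \approx \iota_g(x_{j-1})\iota_g(u_j)$, and likewise for $h$, the distance between $\iota_g(x_j)$ and $\iota_h(x_j)$ grows by $O(\eta R)$ at each step. Thus $d(\iota_g(x),\iota_h(x))=O(\eta|x|+\eta R)$. With \eqref{eqconj} we obtain
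	\[
	d(\iota_g(x),x) \leq O(\eta|x|+\eta R)+2D.
	\]
	This shows $\limsup \kappa(r)/r=O(\eta)$, and $\eta$ was arbitrary.
\end{proof}

\subsection{Monomials}

\begin{notation}
	Let $N=2^k$. We define the \emph{balanced product} $\Pi(z_1,\dots,z_N)$ recursively. It is $z_1$ if $k=0$. Otherwise it is the balanced product of the first half times that of the second half. Given $s_1,\dots,s_N \in X$, we put
	\[
	\mu(a)=\Pi(s_1^{a_1},\dots,s_N^{a_N}) \quad \text{for } a \in \N^N, \text{ where } \N=\{0,1,2,\dots\}.
	\]
	We denote the $j$-th standard basis vector by $\mathbf 1_j$ and the $\ell^1$-norm by $\|\cdot\|_1$.
\end{notation}

The point of the next lemma is that a new letter can be moved to its place with a single commutation.

\begin{lemma} \label{leminsert}
	For all $a$ and $j$ there is $g \in X$ with
	\[
	d\big(\mu(a+\mathbf 1_j),\,\mu(a)\iota_g(s_j)\big)=O(k+1).
	\]
\end{lemma}

\begin{proof}
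	For $k=0$ take $g=e$. For $k \geq 1$ write $\mu(a)=pq$, where $p$ and $q$ are the two halves, and apply the induction hypothesis to the half containing $j$. We have
	\[
	p(q\,\iota_g(s_j)) \approx (pq)\iota_g(s_j) \quad \text{and} \quad (p\,\iota_g(s_j))q \approx (pq)\iota_{gq}(s_j).
	\]
	So by (N1) the error grows by $O(1)$ from $k-1$ to $k$.
\end{proof}

\begin{proposition} \label{proproots}
	For every $\eps>0$ there are constants $M$ and $D$ with the following properties.
	\begin{itemize}
		\item[a)] Every ball $B(r)$ is covered by $M$ sets of diameter at most $\eps r+D$.
		\item[b)] For all $y \in X$ and $m \geq 1$ there is $x \in X$ with
		\[
		|x| \leq O(|y|/m)+D \quad \text{and} \quad d(x^m,y) \leq \eps|y|+Dm.
		\]
	\end{itemize}
\end{proposition}

\begin{proof}
	Let $0<\eta<1$. It is enough to prove both statements with $O(\eta)$ in place of $\eps$. By thinness and Proposition \ref{propsublinear} there are $R \geq 1/\eta$ and points $s_1,\dots,s_N \in B(2R)$, possibly with repetitions, such that
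	\begin{itemize}
		\item every point of $B(R)$ lies within $\eta R$ of some $s_j$;
		\item $N=2^k$ with $k \leq \eta R+1$;
		\item $\kappa(2R) \leq \eta R$.
	\end{itemize}
	We take $R$ so large that the increments of $R/2$-chains lie in $B(R)$. Below, $D_1,D_2,\dots$ are constants that may depend on these choices, but not on $r$, $y$ or $m$. Lemma \ref{leminsert} gives
	\begin{equation} \label{eqmonomial}
	d\big(\mu(a+\mathbf 1_j),\mu(a)s_j\big)=O(\eta R) \quad \text{and} \quad d(\mu(a),\mu(a'))=O(R\|a-a'\|_1).
	\end{equation}
	
	\emph{Step 1: Every element is close to a monomial.}
	Take an $R/2$-chain $y_0,\dots,y_l$ to $y$, and approximate each increment within $\eta R$ by one of the $s_j$. Let $a(t) \in \N^N$ count how often each $s_j$ is used in the first $t$ steps. By (N1) and \eqref{eqmonomial}, the distance between $y_t$ and $\mu(a(t))$ grows by $O(\eta R)$ at each step. So $a=a(l)$ satisfies
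	\begin{equation} \label{eqclose}
	\|a\|_1=O(|y|/R+1) \quad \text{and} \quad d(y,\mu(a)) \leq O(\eta|y|)+D_1.
	\end{equation}
	
	\emph{Step 2: Proof of a).}
	For $y \in B(r)$ the vector $a$ lies in a fixed cube of side length $O(r/R+1)$. Divide this cube into $M=\lceil N/\eta \rceil^N$ congruent cubes. Each has $\ell^1$-diameter $O(\eta(r/R+1))$. By \eqref{eqmonomial} and \eqref{eqclose}, the points $y$ whose vectors lie in one of them form a set of diameter at most $O(\eta r)+D_2$.
	
	\emph{Step 3: Proof of b).}
	Put $b_j=\lfloor a_j/m \rfloor$, $z_j=s_j^{b_j}$ and $x=\mu(b)$. By (N1) and Lemma \ref{lempowers}, the point $x$ and all partial products occurring in $\Pi(z_1,\dots,z_N)$ lie in $B(r)$ for some $r=O(R\|b\|_1+N)$. Since
	\begin{equation} \label{eqb}
	m\|b\|_1 \leq \|a\|_1=O(|y|/R+1),
	\end{equation}
	we obtain $|x| \leq O(|y|/m)+D_3$.
	
	Apply statement 3.\ of Lemma \ref{lempowers} to each of the $N-1$ multiplications in $\Pi(z_1,\dots,z_N)$. As $N$ is fixed and $\kappa$ is sublinear, this yields
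	\[
	d\big(x^m,\Pi(z_1^m,\dots,z_N^m)\big) \leq Nm(\kappa(r)+O(1)) \leq m(\eta R\|b\|_1+D_4).
	\]
	Statement 2.\ of the same lemma gives
	\[
	d\big(\Pi(z_1^m,\dots,z_N^m),\mu(mb)\big)=O(m\|b\|_1+mN).
	\]
	Finally, $d(\mu(mb),\mu(a))=O(RmN)$ by \eqref{eqmonomial}. We add these three estimates to \eqref{eqclose} and use \eqref{eqb} and $1/R \leq \eta$. The result is $d(x^m,y) \leq O(\eta|y|)+D_5m$.
\end{proof}

\begin{remark} \label{remexact}
	The bound $2^{\eta R}$ in the definition of thinness was needed only to control the error in Lemma \ref{leminsert}. If $X$ is a group with a conjugation-invariant word metric, this error is zero. In that case the results of this section and the next hold as soon as, for some $r$, every ball is covered by finitely many balls of radius $r$.
\end{remark}

\section{No distortion}

We still assume that $X$ is thin. The key to Theorem \ref{thmmain} is the following estimate.

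\begin{proposition} \label{propescape}
	There are $c>0$ and $r_0>0$ such that $|x^m| \geq cm|x|$ whenever $|x| \geq r_0$ and $m \geq 1$.
\end{proposition}

\begin{remark}[\emph{Strategy of the proof}]
	All cones of $X$ turn out to be abelian Lie groups. Taking powers maps the cone at one scale onto the cone at any larger scale, so the dimension can only decrease. Once it is minimal, the power maps are isomorphisms. A counterexample to Proposition \ref{propescape} would lie in the kernel of one of them.
\end{remark}

\subsection{Power maps between cones}

\begin{lemma} \label{lemlie}
	Every cone $X_S$ is a proper metric space. As a topological group it is isomorphic to $\R^a \times (\R/\Z)^b$ for some $a,b \geq 0$.
\end{lemma}

\begin{proof}
	By Proposition \ref{propsublinear} and \eqref{eqconj} the group $X_S$ is abelian. Apply Proposition \ref{proproots}a) with $\eps=1/4$ to the balls $B(2tS_i)$. It follows that every ball of radius $t$ in $X_S$ is covered by $M$ balls of radius $t/2$. Since $X_S$ is complete, it is proper. Its Hausdorff dimension is finite, and hence so is its topological dimension \cite{hw41}. A locally compact, locally connected group of finite dimension is a Lie group \cite{mz55}. So $X_S$ is a connected abelian Lie group.
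\end{proof}

\begin{lemma} \label{lempowermap}
	Let $S$ be a scale and $m=(m_i)$ a sequence of positive integers. Put $mS=(m_iS_i)$. Then
	\[
	P_m \colon X_S \to X_{mS}, \quad [x_i] \mapsto [x_i^{m_i}]
	\]
	is a continuous surjective homomorphism. If $m_i \to \infty$, its kernel contains every compact subgroup of $X_S$.
\end{lemma}

\begin{proof}
	By statement 1.\ of Lemma \ref{lempowers} the map is well-defined and $1$-Lipschitz. By statement 3.\ and Proposition \ref{propsublinear} it is a homomorphism.
	
	Let $y=[y_i] \in X_{mS}$ and $\eps>0$. Applying Proposition \ref{proproots}b) to $y_i$ and $m_i$, we find $x \in X_S$ with $|x|=O(|y|)$ and $d(P_m(x),y) \leq \eps|y|$. The bound on $|x|$ is independent of $\eps$, and $X_S$ is proper. So $y$ lies in the image.
	
	Now let $m_i \to \infty$ and $x=[x_i] \in X_S$. Fix $l \geq 1$ and divide $m_i$ by $l$ with remainder. Statements 1.\ and 2.\ of Lemma \ref{lempowers} give
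	\[
	|x_i^{m_i}| \leq \frac{m_i}{l}\,|x_i^l|+l\,|x_i|+O(m_i+l).
	\]
	Dividing by $m_iS_i$ we get $|P_m(x)| \leq |x^l|/l$. If $x$ lies in a compact subgroup, the right hand side tends to $0$ as $l \to \infty$.
\end{proof}

\begin{notation}
	Let $T$ be a scale for which $n=\dim X_T$ is as small as possible. Rounding up does not change the cone, so we assume that the $T_i$ are integers.
\end{notation}

\begin{lemma} \label{lemstable}
	Let $S$ be a scale with $S_i \geq T_i$ for all $i$. Then $X_S \cong \R^n$, and every power map $P_m \colon X_S \to X_{mS}$ is injective.
\end{lemma}

\begin{proof}
	Put $l_i=\lfloor S_i/T_i \rfloor$. Then $S_i/2 \leq l_iT_i \leq S_i$, so $X_S=X_{lT}$ as topological groups. By Lemma \ref{lempowermap} this group is a quotient of $X_T$. By minimality it has dimension $n$.
	
	The same applies to $X_{mS}$, so every $P_m$ has discrete kernel. Taking $m_i \to \infty$ we see that $X_S$ contains no circle. Hence $X_S \cong \R^n$, and for the same reason $X_{mS} \cong \R^n$ for every $m$. A continuous surjective endomorphism of $\R^n$ is injective.
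\end{proof}

\begin{proof}[Proof of Proposition \ref{propescape}]
	Otherwise there are $x_i \in X$ and $m_i \geq 1$ with $|x_i| \geq T_i$ and $|x_i^{m_i}| \leq m_i|x_i|/i$. Let $S_i=|x_i|$. Then $[x_i]$ is a non-trivial element of $X_S$ in the kernel of $P_m$. This contradicts Lemma \ref{lemstable}.
\end{proof}

\subsection{From sublinear to bounded errors}

\begin{proposition} \label{propbounded}
	The function $\kappa$ is bounded.
\end{proposition}

\begin{proof}
	Let $x,g \in X$ and put $z=\iota_g(x)x^{-1}$. Then $\iota_g(x) \approx zx$ and $|z|=d(\iota_g(x),x)+O(1)$. By Lemma \ref{lempowers}, consecutive terms in the list
	\[
	z^mx^m, \qquad (zx)^m, \qquad \iota_g(x)^m, \qquad \iota_g(x^m)
	\]
	have distance at most $m(\kappa(|z|)+O(1))$, $O(m)$ and $O(m)$, respectively. By \eqref{eqconj} the last term lies within $2|g|+O(1)$ of $x^m$. Therefore
	\[
	|z^m| \leq m(\kappa(|z|)+O(1))+2|g|.
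	\]
	Divide by $m$ and let $m \to \infty$. By Proposition \ref{propescape}, either $|z|<r_0$ or $c|z| \leq \kappa(|z|)+O(1)$. Since $\kappa$ is sublinear, $|z|$ is bounded independently of $x$ and $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
	It remains to derive c) from a) or b). By Lemma \ref{lemnormal} and Corollary \ref{corthin} we may assume that $X$ satisfies (N1)--(N3) and is thin.
	
	By Lemma \ref{lemstable} we can identify the topological group $X_T$ with $\R^n$. The cone metric and the Euclidean metric are both invariant and proper, so they have the same bounded sets. In either metric, an element of norm $t$ is a sum of $O(t+1)$ elements of norm at most $1$. Hence the identification is a quasi-isometry. We will show that
	\[
	q \colon X \to X_T, \quad x \mapsto [x^{T_i}]
	\]
	is a coarse isomorphism. We write $X_T$ additively.
	
	\emph{Step 1: The map $q$ is almost additive and a quasi-isometric embedding.}
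	Lemma \ref{lempowers} and Proposition \ref{propbounded} give a constant $\Delta$ with
	\[
	d(q(x),q(y)) \leq d(x,y)+C \quad \text{and} \quad d(q(xy),q(x)+q(y)) \leq \Delta.
	\]
	Proposition \ref{propescape} gives $|q(x)| \geq c(|x|-r_0)$. Since $y \approx x(x^{-1}y)$, we conclude that
	\[
	d(q(x),q(y)) \geq |q(x^{-1}y)|-\Delta-O(1) \geq c\,d(x,y)-\Delta'
	\]
	for some constant $\Delta'$.
	
	\emph{Step 2: There is $D'$ with $d(v,q(X)) \leq |v|/2+D'$ for all $v \in X_T$.}
	Take $M$ and $D$ from Proposition \ref{proproots} for some $\eps>0$. Let $v=[y_i]$ and apply part b) to $y_i$ and $T_i$. We get points $x_i$ with
	\[
	d([x_i^{T_i}],v) \leq \eps|v|+D.
	\]
	For $\omega$-almost all $i$ they lie in a fixed ball of radius $r=O(|v|+1)+D$. By part a), $\omega$-almost all of them lie in a single set of diameter at most $\eps r+D$. For a point $x$ of this set, Lemma \ref{lempowers} gives
	\[
	d(q(x),v) \leq \eps|v|+\eps r+2D+C.
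	\]
	This is what we want once $\eps$ is small in terms of $C$.
	
	\emph{Step 3: The image of $q$ is coarsely dense.}
	Let $v \in X_T$ and $t=d(v,q(X))$. Choose $x$ with $|v-q(x)| \leq t+1$. By Step 2 there is $y$ with
	\[
	|v-q(x)-q(y)| \leq (t+1)/2+D'+1.
	\]
	Thus $t \leq d(v,q(xy)) \leq (t+1)/2+D'+1+\Delta$, which bounds $t$ independently of $v$.
\end{proof}

\begin{remark} \label{remdichotomy}
	Asymptotic dimension entered the proof only through Lemma \ref{lemlebesgue}. So a large-scale geodesic coarse group either is coarsely isomorphic to some $\R^n$ or has flats of every dimension.
\end{remark}

\section{Bi-invariant metrics}

A \emph{quasimorphism} on a group $G$ is a function $\varphi \colon G \to \R$ for which $\varphi(gh)-\varphi(g)-\varphi(h)$ is bounded. It is \emph{homogeneous} if $\varphi(g^m)=m\varphi(g)$ for all $m \in \Z$. Every quasimorphism is at bounded distance from its homogenization $g \mapsto \lim \varphi(g^m)/m$, and a bounded homogeneous quasimorphism is zero.

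\begin{proof}[Proof of Theorem \ref{thmnorms}]
	A group with a bi-invariant metric is a coarse group. By Theorem \ref{thmmain} there is a coarse isomorphism $q=(q_1,\dots,q_n) \colon G \to \R^n$, where necessarily $n=\asdim G$. It is a quasi-isometry. The $q_j$ are quasimorphisms, and after homogenizing we may assume that they lie in $Q$. They are linearly independent because $q(G)$ is coarsely dense.
	
	Let $\varphi \in Q$ and let $p \colon \R^n \to G$ be a quasi-inverse of $q$. Then $\varphi \circ p$ is a quasimorphism on $\R^n$ that is bounded on bounded sets. Its homogenization $\lambda$ is additive, since $\R^n$ is abelian, and bounded on bounded sets. So $\lambda$ is linear. The homogeneous quasimorphism $\varphi-\lambda \circ q$ is bounded and hence zero. Thus $q_1,\dots,q_n$ is a basis of $Q$. Any other basis differs from it by a linear automorphism of $\R^n$.
\end{proof}

\begin{corollary} \label{corstable}
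	Let $G$ be a group with a bi-invariant, large-scale geodesic metric of finite asymptotic dimension. Then there is $K \geq 1$ such that
	\[
	|g| \leq K \lim_{m \to \infty} \frac{|g^m|}{m}+K \quad \text{for all } g \in G.
	\]
\end{corollary}

\begin{proof}
	Let $q \colon G \to \R^n$ be given by a basis of $Q$. There is $L \geq 1$ with $|g| \leq L\|q(g)\|+L$ and $\|q(g)\| \leq L|g|+L$ for all $g$. Apply the second inequality to $g^m$, divide by $m$ and insert the limit into the first.
\end{proof}

\begin{example}
	Let $H$ be a group and endow $[H,H]$ with commutator length. By Corollary \ref{corstable}, this space has infinite asymptotic dimension as soon as there are elements with bounded stable commutator length and unbounded commutator length. Muranov \cite{m10} constructed finitely generated simple groups on which stable commutator length vanishes while commutator length is unbounded. These groups therefore have infinite asymptotic dimension with respect to commutator length.
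\end{example}

\begin{example}
	Let $\Sigma$ be an infinite generating set of $\Z$. The only homomorphism $\Z \to \R$ that is bounded on $\Sigma$ is zero. So the Cayley graph of $\Z$ with respect to $\Sigma$ has finite diameter or infinite asymptotic dimension.
\end{example}

\end{document}
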